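# Rationality of the Moduli Space of Unordered Points in the Projective Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** The action of $PGL_3$ on the symmetric power $\mathrm{Sym}^m\mathbb P^2$ is studied. For all sufficiently large $m$ it is determined up to equivariant birational equivalence. The quotient, which is the moduli space of $m$ unordered points in the plane, is shown to be rational for these $m$. The main step is an equivariant birational map which separates six points from the others. It is obtained from the resolution of the general ideal sheaf by exceptional bundles.

## 1. Introduction

In the 1980s Katsylo [14] and Bogomolov and Katsylo [2] proved that the moduli space of $m$ unordered points on the projective line is rational. Here we take up the same question for the plane, over $\mathbb C$. Put $X_m=\mathrm{Sym}^m\mathbb P^2$ and $G=PGL_3$. The moduli space of ordered points is rational because four points fix a frame, and $X_m$ is rational by a theorem of Mattuck [19]. Much less is known about $X_m/G$. It is rational for $m\le5$ by dimension, and for $m=7$ by a theorem of Katsylo (see [3]). The case $m=6$ is recorded as open in [22], although Dolgachev proved the rationality of a further quotient by an involution (see [1]). We know of no earlier result covering infinitely many $m$.

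Write $\simeq$ for $G$-equivariant birational equivalence. Let $G$ act trivially on $\mathbb A^n$, by translation on itself, and by conjugation on the space $\mathbb M$ of pairs of $3\times3$ matrices. We prove the following.

*For all sufficiently large $m$ the moduli space $X_m/G$ is rational. More precisely,*
$$X_m\simeq\begin{cases}G\times\mathbb A^{2m-8},&3\nmid m,\\ \mathbb M\times\mathbb A^{2m-18},&3\mid m.\end{cases}\tag{1}$$

In Secs. 2 and 3 we collect some facts on Grassmann bundles and on the action of $G$ on Kronecker modules. In Sec. 4 we present $X_m$ as a Grassmann bundle over a moduli space of such modules. In Sec. 5 we show how this can be used to separate six points from the others. The argument is carried out in Secs. 6 and 7, where several infinite families of values of $m$ need special treatment. In Sec. 8 we deduce (1).

By association of point sets [7], it follows that the moduli space of $n+4$ unordered points in $\mathbb P^n$ is also rational for large $n$. We do not compute the threshold in (1), and the question is not settled here for all small $m$. Some explicit values, beginning with $m=29$, are given in Sec. 8.

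The analogous theorem for plane curves of large degree is due to Böhning and von Bothmer [4]. Stable rationality of $X_m/G$ follows from results of Formanek [9] and Kollár [17], so our task is to remove the stabilization. The resolutions we use are those of Huizenga [12] and of Coskun, Huizenga and Woolf [6]. The method of comparing Grassmann bundles by their weights comes from King and Schofield [16, 20].

## 2. Grassmann Bundles over Free Actions

Let $V=\mathbb C^3$, $H^0(\mathcal O(1))=V^*$ and $\tilde G=SL(V)$. We call a $G$-variety $D$ *free* if its general stabilizer is trivial. Then $D\to D/G$ is generically a principal bundle, and a $G$-variety over $D$ is determined up to $\simeq$ by the variety over $\mathbb C(D/G)$ to which it descends. For $m\ge5$ the variety $X_m$ is free, since $S_m$ acts faithfully on the moduli space of ordered points.

### 2.1 Kronecker Modules

Let $W$ be a $\tilde G$-module of dimension $N$ on which the center acts by a nontrivial character. A Kronecker module of dimension $(a,b)$ is an element
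$$T\in R=\mathrm{Hom}(A,B\otimes W),\qquad \dim A=a,\quad \dim B=b.$$
These modules form a hereditary category, with Euler form and associated quadratic form
$$\langle(a,b),(a',b')\rangle=aa'+bb'-Nab',\qquad q=Nab-a^2-b^2.\tag{2}$$
If $q>0$, the general $T$ has only scalar endomorphisms [13]. We then write $Y=Y(W;a,b)$ for the rational quotient of $R$ by $\Gamma=GL(A)\times GL(B)$. It is a $G$-variety of dimension $q+1$.

The reflection of $T$ is the module $B\to(\mathrm{coker}\,T)\otimes W^*$, of dimension $(b,Nb-a)$. Reflection and its inverse preserve $q$, and they give equivariant equivalences on general modules. By using them to decrease $a+b$, one reaches a dimension vector with
$$2a\le Nb,\qquad 2b\le Na.\tag{3}$$

### 2.2 Weights

Let $C\cong\mathbb G_m\times\mu_3$ be the group of scalar triples in $\Gamma\times\tilde G$ which act trivially on $R$. Let $D$ be a $G$-variety over $Y$. By a *bundle* on $D$ we mean a $\Gamma\times\tilde G$-equivariant vector bundle on a dense open subset of $D\times_YR$, on which $C$ acts by a character. This character is its *weight*. When no $Y$ is present, we take $\Gamma$ trivial and $C=\mu_3$.

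Suppose that $D$ is free. Bundles of trivial weight descend to $D/G$ and are generically trivial. This is the no-name lemma. Bundles of any fixed weight are, generically, the modules over a division algebra over $\mathbb C(D/G)$. They are therefore classified by their ranks. The ranks which occur are the multiples of one integer, the *index* of the weight.

Let $U'=U/U''$ be a quotient of a bundle $U$, with ranks $s\le u'\le u$. If $\mathrm{Gr}(s,U')$ is free, then
$$\mathrm{Gr}(s,U)\simeq\mathrm{Gr}(s,U')\times\mathbb A^{s(u-u')}.\tag{4}$$
Indeed, the subspaces lifting $L'\subset U'$ form an affine space under $\mathrm{Hom}(L',U'')$, which has trivial weight.

When $D$ itself is free, (4) applies to any $U'$ of the same weight as $U$ with $s\le u'\le u$. In particular, $\mathrm{Gr}(s,U)\simeq D\times\mathbb A^{s(u-s)}$ if the index divides $s$.

### 2.3 Triangles and Standard Actions

For free $D$ there is an equivalence over $D$
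$$D\times X_3\simeq D\times\mathbb A^6.\tag{5}$$
This is a case of a theorem of Krashen and Saltman [18], and we recall the argument of [17]. Sending a traceless matrix to its three eigenlines gives a map $\mathfrak{sl}_3\dashrightarrow X_3$, whose fibres are open subsets of linear planes. After descent to $\mathbb C(D/G)$, a general affine subspace of codimension two meets the general fibre once.

Put $\Sigma=X_3\times X_3$. This variety is free, and $D\times\Sigma\simeq D\times\mathbb A^{12}$ for free $D$.

We call a $G$-variety *standard* if it is equivalent to some $G\times\mathbb A^n$ or $\mathbb M\times\mathbb A^n$. Its quotient is then rational, because $\mathbb M/G$ is rational [9].

The stabilizer $P\subset G$ of a point is a rational group of dimension six, and its torsors over fields are trivial. Hence $\mathbb M\times\mathbb P^2\simeq G\times(\mathbb M/P)$, and $(\mathbb M/P)\times\mathbb A^6$ is rational. Thus
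$$\mathbb M\times\mathbb P^2\times\mathbb A^6\ \text{ is standard.}\tag{6}$$

Kollár [17, Theorem 1] proves that the $m$-th symmetric power of a Severi–Brauer variety of index $i$ is stably birational to its $\gcd(m,i)$-th symmetric power. Apply this to the form of $\mathbb P^2$ over $\mathbb C(\mathbb M/G)$. Since $X_m\times\mathbb M\simeq X_m\times\mathbb A^{18}$, equations (5) and (6) show that, for each $m\ge5$,
$$X_m\times\mathbb A^n\ \text{ is standard for some }n=n(m).\tag{7}$$

## 3. A Note on Generic Stabilizers

We claim that
$$Y(W;a,b)\text{ is free if }q>240.\ \text{ For }N=3\text{ it suffices that }q\ge24.\tag{8}$$

We may assume (3). In a complex linear algebraic group, the unipotent elements and the elements of finite order generate a dense subgroup. So it is enough to consider elements $\tau=(g_A,g_B,h)\in\Gamma\times\tilde G$ of these two kinds, with $h$ noncentral. They form countably many conjugacy classes. We show that, for each class, the modules fixed by one of its members lie in a proper subvariety of $R$. This suffices because the locus with nontrivial stabilizer is constructible.

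The dimension of the fixed space of $\tau$ in any representation is the integral of the character against a probability measure $\nu$. If $\tau$ has finite order, take the uniform measure on the group it generates. If $\tau$ is unipotent, embed it in the image of an $SL_2$ and take $(1+\cos t)\,dt/2\pi$ on the circle $\mathrm{diag}(e^{it},e^{-it})$. Every irreducible character of $SL_2$ has integral one for this measure.

By (3), the maximum of $Nxy-x^2-y^2$ on $[0,a]\times[0,b]$ is $q$. On this rectangle we therefore have
$$wxy-x^2-y^2\le wq/N\qquad(0\le w\le N).$$
Let $z_A,z_B,z_W$ be the dimensions of the centralizers of $\tau$ in $\mathrm{End}\,A$, $\mathrm{End}\,B$, $\mathrm{End}\,W$. Then
$$\dim R^\tau-z_A-z_B\le\int\big(|\chi_A\chi_B\chi_W|-|\chi_A|^2-|\chi_B|^2\big)\,d\nu\le\frac qN\int|\chi_W|\,d\nu\le\frac{q\sqrt{z_W}}N.$$
The conjugacy class of $\tau$ has dimension at most $a^2-z_A+b^2-z_B+6$. So the translates of $R^\tau$ sweep out a set of codimension at least
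$$q\big(1-\sqrt{z_W}/N\big)-6.\tag{9}$$
For $N=3$ we have $z_W\le5$, and (9) is positive when $q\ge24$.

For general $N$ we use generation by conjugates, a familiar way of bounding eigenspaces (compare [11]). Let $\delta(h)$ be the smallest codimension of an eigenspace of $h$ in $W$. Then
$$z_W\le N(N-\delta(h)),\qquad\delta(hh')\le\delta(h)+\delta(h').$$
The class of $h$ in the simple group $G$ has dimension at least four, and the dimensions of its powers increase until they reach eight. Its fifth power is thus dense, and its tenth power is $G$.

Two generators of a dense subgroup of $\tilde G$ have no common eigenvector in $W$. It follows that $20\,\delta(h)\ge N$. So (9) is at least $q/40-6$, which proves (8).

## 4. Resolutions by Exceptional Bundles

### 4.1 The Kronecker Fibration

We first recall what we need from [8, 12, 6]. The exceptional bundle $E_\gamma$ of slope $\gamma$ is stable and $\tilde G$-homogeneous. Each exceptional slope has two parents $\alpha<\gamma<\beta$. They are $\gamma\pm1$ if $\gamma$ is an integer. Otherwise $\beta-\alpha\le1$ and $\mathrm{rk}\,E_\gamma\ge2\,\mathrm{rk}\,E_\alpha\,\mathrm{rk}\,E_\beta$.

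Any three consecutive terms of the sequence
$$\dots,E_\alpha,\ E_\gamma,\ E_\beta,\ E_{\alpha+3},\ E_{\gamma+3},\dots$$
form a strong exceptional collection, called a triad. The ranks of exceptional bundles are the Markov numbers $1,2,5,13,\dots$.

For each $m\ge2$ there is an exceptional slope $\gamma=\sqrt{2m}+O(1)$ with the following property ([12], [6, Secs. 5 and 6]). Put
$$r=\mathrm{rk}\,E_\gamma,\qquad\chi=\chi(E_\gamma\otimes I_Z),\qquad s=|\chi|.$$
The ideal sheaf of a general $Z\in X_m$ has a resolution
$$0\to E_{-\gamma-3}^{\,s}\oplus E_{-\alpha-3}^{\,a}\to E_{-\beta}^{\,b}\to I_Z\to0\qquad(\chi\le0),\tag{10}$$
$$0\to E_{-\alpha-3}^{\,b}\to E_{-\beta}^{\,a}\oplus E_{-\gamma}^{\,s}\to I_Z\to0\qquad(\chi>0).\tag{11}$$
Here $W=\mathrm{Hom}(E_\beta,E_{\alpha+3})$ has dimension $N=3r$. The corresponding Kronecker moduli space has positive dimension [6, Proposition 6.3], so that $q>0$. For integral $\gamma$ these are the classical resolutions of Gaeta.

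Put $\epsilon=1$ in case (10) and $\epsilon=-1$ in case (11). After dualizing (11), both take the form
$$F^s\oplus(A\otimes E_1)\to B\otimes E_2\to Q\to0,\tag{12}$$
where $(F,E_1,E_2)$ is a triad and $W=\mathrm{Hom}(E_1,E_2)$. The cokernel is $Q=I_Z$ for $\epsilon=1$ and $Q\cong\mathcal O_Z$ for $\epsilon=-1$. We write $\rho=\mathrm{rk}\,F$, which here equals $r$, and $r_i=\mathrm{rk}\,E_i$.

The bundle $F^*\otimes E_2(-2)$ is $0$-regular, hence globally generated. Indeed, by Serre duality this amounts to
$$\mathrm{Ext}^1(E_2,F)=0,\qquad\mathrm{Hom}(E_2,F(1))=0.$$
The first holds in a triad. The second holds by stability, since the slope of $E_2$ exceeds that of $F$ by at least two. The same argument applies to $E_1^*\otimes E_2(-2)$ when $r\ge2$. For $r=1$ we have $E_1^*\otimes E_2=\mathcal O(1)$.

By Bertini's theorem, a general $T:A\otimes E_1\to B\otimes E_2$ is therefore injective. Its cokernel $S$ has rank
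$$br_2-ar_1=s\rho+\epsilon,$$
and is locally free outside a finite set if this rank is positive. The spaces $U=\mathrm{Hom}(F,S)$ form a bundle on $Y=Y(W;a,b)$, which is a quotient of $B\otimes\mathrm{Hom}(F,E_2)$.

Having an ideal sheaf as cokernel is an open condition on the maps in (10) and (11). Also, an isomorphism of ideal sheaves lifts uniquely to their resolutions, by exceptionality. Dividing by the automorphisms of the terms in (12), we find
$$X_m\simeq\mathrm{Gr}(s,U).\tag{13}$$
A subspace $L\subset U$ corresponds to the set $Z$ for which $Q=\mathrm{coker}(F\otimes L\to S)$.

Let a subscript $p$ denote the fibre at a point. Conics separate six points which lie on no conic. By the global generation above, for any six such points
$$U\to\bigoplus_p\mathrm{Hom}(F_p,S_p)\ \text{ is onto.}\tag{14}$$
Moreover, $\chi(S,F)=0$ and $c_1(S)=s\,c_1(F)$. Riemann–Roch gives $u=\chi(F,S)-\chi(S,F)=3|c_1(F)|$ for the rank of $U$. Thus
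$$u\ge6\rho(s\rho-1),\qquad u\ge3\rho\gamma.\tag{15}$$

### 4.2 The Module $W$

For a $\tilde G$-module $M$, let $\ell(M)$ be the largest sum of the two Dynkin labels of an irreducible constituent. This number is unchanged by duality and is subadditive on tensor products. By Weyl's formula, each constituent has dimension at most $(\ell(M)+2)^3/8$.

We claim that the center acts on $W$ by a nontrivial character, and that
$$2^{\ell(W)-1}\le r.\tag{16}$$

Attach to a triad $(E,E',E'')$ the three modules
$$\mathrm{Hom}(E,E'),\qquad\mathrm{Hom}(E',E''),\qquad\mathrm{Hom}(E'',E(3)).$$
For line bundles all three are $V^*$. Every other such triple is reached from this one by mutations which ascend the Markov tree [8, 10, 5]. A mutation replaces two modules $W_1,W_2$, of dimensions $3n_1,3n_2$, by their duals. It replaces the third by a quotient of $W_1\otimes W_2$ of dimension $3n$, where $n\ge2n_1n_2$.

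The three modules therefore keep a common nontrivial central character. Inequality (16) follows by induction, since $2^{\ell(W_1)+\ell(W_2)-1}\le2n_1n_2\le n$.

## 5. Separating Six Points

In this section we assume only that $X_m$ has a description of the form (13), with $s\ge1$ and $U=\mathrm{Hom}(F,S)$. The sheaf $S$ is to have rank $s\rho+\epsilon\ge1$ and to be locally free outside a finite set. The bundle $F$ is to be homogeneous, with the center acting by scalars, but it need not be exceptional.

Let $j=6$ or $9$. Suppose that, for general $Z$ and any $j$ of its points,
$$U\to\bigoplus_p\mathrm{Hom}(F_p,Q_p)\ \text{ is onto.}\tag{17}$$
Let $U'$ be a bundle on $Y$ of the same weight as $U$, with $s\le u'\le u-2j\rho$. Suppose that $X'=\mathrm{Gr}(s,U')$ is free. We claim that
$$\Sigma\times X_{m-j}\simeq\Sigma\times X'\times\mathbb A^n,\qquad n=2(m-j)-\dim X'.\tag{18}$$

First note that $S$ is locally free at the points of a general $Z$. The variety of pairs $(Z,p)$ with $p\in Z$ is irreducible, so otherwise $Z$ would be contained in the finite singular set of $S$. This is impossible, since $X_m\dashrightarrow Y$ has fibres of positive dimension.

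For $x\in\Sigma$, let $\sigma(x)$ be the union of the two triangles if $j=6$. If $j=9$, add a third triangle which depends equivariantly on $x$, using a general constant section of (5). In both cases a general $Z\supset\sigma(x)$ lies in the open set where (13) is an isomorphism. Also, $S$ is locally free at the points of $\sigma(x)$, and (17) holds for them. The variety of pairs $(x,Z)$ with $Z\supset\sigma(x)$ is equivalent to $\Sigma\times X_{m-j}$.

At a point of $Z$ the fibre $Q_p$ has dimension $\kappa$, where $\kappa=2$ for $\epsilon=1$ and $\kappa=1$ for $\epsilon=-1$. At other points it has dimension $\kappa-1$. Let $D$ be the irreducible variety of triples
$$\big(x,\ y,\ (Q_p)_{p\in\sigma(x)}\big),\qquad x\in\Sigma,\quad y\in Y,$$
where now each $Q_p$ is an arbitrary quotient of $S_p$ of dimension $\kappa$. Restrict to the nonempty open subset where the map (17) is onto, and let $U_D$ be its kernel. The rank of $U_D$ is $u-j\kappa\rho\ge u'$.

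A pair $(x,Z)$ as above gives a point of $\mathrm{Gr}(s,U_D)$. Conversely, take a point of $\mathrm{Gr}(s,U_D)$ whose subspace $L$ lies in the open set where (13) is an isomorphism. The cokernel of $F\otimes L\to S$ maps onto each prescribed $Q_p$. Hence the corresponding $Z$ contains $\sigma(x)$, and the $Q_p$ are the fibres of this cokernel. The two constructions are inverse to each other. Since $D$ is free, (4) gives
$$\Sigma\times X_{m-j}\simeq\mathrm{Gr}(s,U_D)\simeq(D\times_YX')\times\mathbb A^{n_1}.$$

It remains to examine the map $D\times_YX'\to\Sigma\times X'$. After descent, its generic fibre is a Weil restriction of forms of the Grassmannian of quotients of $S_p$. The restriction is taken along the étale algebra defined by $\sigma(x)$.

Let $L'$ be the tautological bundle on $X'$. The bundles $L'\otimes F_p$ and $S_p$ have the same weight, and their ranks $s\rho$ and $s\rho+\epsilon$ are coprime. So the index is one. These Grassmannians are then rational, and so is their Weil restriction. This proves (18).

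Now take $j=6$, and suppose that $U'$ is a quotient of $U$. In (4) we have $s(u-u')\ge12$, so by (5) we can replace a factor $\mathbb A^{12}$ by $\Sigma$. Comparison with (18) gives
$$X_m\simeq\Sigma\times X_{m-6}.\tag{19}$$

If $Y$ is free, a suitable $U'$ exists as soon as
$$u\ge3(s\rho+1)+12\rho.\tag{20}$$
To see this, note that each of $A$ and $B$ acquires the weight of $U$ when tensored with one of $\mathbb C,V,V^*$. The index $\iota$ of this weight therefore divides $3a$ and $3b$, and hence $3\,\mathrm{rk}\,S$. The least multiple $u'$ of $\iota$ with $u'\ge s$ satisfies
$$u'\le\max(\iota,2s)\le3(s\rho+1).$$

In checking (17) we shall twice use an elementary fact. If $J\le m$ is fixed, $d$ is large and $m+2J\le h^0(\mathcal O(d))$, then for general $Z$ and any $J$ of its points
$$H^0(I_Z(d))\to\bigoplus_pI_Z(d)_p\ \text{ is onto.}\tag{21}$$
Indeed, $J$ double points impose independent conditions in large degree. Each further general point imposes a new condition as long as sections remain.

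## 6. The Case $\chi\ne0$

We now prove (19) for all large $m$ with $\chi\ne0$. When $\mathrm{rk}\,S\ge1$, condition (17) with $j=6$ follows from (14), and we need only find $U'$.

### 6.1 A Base of Large Dimension

Suppose that $q>240$ and $\mathrm{rk}\,S\ge1$. Then $Y$ is free by (8). By (15) we have $3(s\rho+1)\le u/2+6$, and $u\ge36\rho$ for large $m$. So (20) holds, and (19) follows.

### 6.2 A Base of Bounded Dimension

Suppose that $q\le240$. Then $(a,b)$ is obtained from a vector $(a_0,b_0)$ satisfying (3) by $t$ reflections, or by $t$ inverse reflections. From (3) we have $q\ge(N/2-1)a_0b_0$. Thus $N$, $a_0$ and $b_0$ are bounded, and only finitely many triads occur up to twist.

The vector $(a,b)$, the sign $\epsilon$ and the triad up to twist determine $m$. Indeed, the rank of $S$ fixes $s$, and $c_1(S)=s\,c_1(F)$ fixes the twist. Hence $t\to\infty$ as $m\to\infty$.

The numbers $a$ and $b$ grow exponentially with $t$, and $b/a$ tends to an irrational root of $x^2-Nx+1$. So $br_2-ar_1$ also grows exponentially, and with it $s$.

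By the definition of reflection, $U$ is a subquotient of $A_0\otimes M$ or of $B_0\otimes M$. Here $M$ is the tensor product of $\mathrm{Hom}(F,E_2)$ with at most $t$ factors $W$ or $W^*$. Its irreducible constituents have dimension $O(t^3)$. A composition series of $M$ thus induces a filtration of $U$ by subbundles, with steps of rank $O(t^3)$.

Choose a term $U''$ of this filtration with rank $e$ satisfying $12\rho\le e=O(t^3)$, and put $U'=U/U''$. For large $m$, (15) gives
$$e<s-1,\qquad\min(s,u'-s)>8.$$
We must show that $\mathrm{Gr}(s,U')$ is free.

Let $h\ne1$ fix a general $y\in Y$. Then $h$ acts on $F^*\otimes S$ and on $U$, up to a scalar. Choose a general point $p$, so that $hp\ne p$. The value of an eigenvector of $h$ at $p$ determines its value at $hp$. By (14), every eigenspace in $U$ therefore has codimension at least $\rho\,\mathrm{rk}\,S\ge s-1>e$. So $h$ is not scalar on $U'$.

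The fixed locus of a nonscalar operator $h$ in $\mathrm{Gr}(s,u')$ has codimension at least $\min(s,u'-s)$. To check this, let $L$ be a fixed subspace. If $h$ acts on $L$ and $U'/L$ by the same scalar, then $L$ lies in a proper eigenspace, which is a condition of codimension at least $s$. Otherwise the tangent space to the fixed scheme is the kernel of $\phi\mapsto h\phi-\phi h$ on $\mathrm{Hom}(L,U'/L)$. Triangularizing $h$ on $L$ or on $U'/L$ shows that this map has rank at least $\min(s,u'-s)$.

The stabilizer of $y$ has dimension at most eight. A general $L$ is therefore fixed by none of its nontrivial elements. So $\mathrm{Gr}(s,U')$ is free, and (19) follows.

### 6.3 Points on a Unique Curve

There remains the case $\mathrm{rk}\,S=0$, that is, $\epsilon=-1$ and $s=\rho=1$. Here
$$(F,E_1,E_2)=(\mathcal O(k),\mathcal O(k+1),\mathcal O(k+2)),\qquad a=b=k,\qquad m=k(k+3)/2.$$
The sheaf $S$ is supported on the unique curve of degree $k$ through $Z$, and Sec. 5 does not apply directly. We shall pass to the base which belongs to $m+3$ points.

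For large $k$ the variety $Y$ is free. The bundle $U$ is a quotient of $B\otimes S^2V^*$ of rank $3k$. It has the same rank and weight as $B\otimes V$, so $X_m\simeq\mathbb P(B\otimes V)$. Thus $X_m$ parametrizes modules $T$ together with an embedding $V^*\subset B$, up to isomorphism.

Write $B=V^*\oplus B'$ and $T=(\psi,T')$. The transpose of $T'$ defines a sheaf
$$S'=\mathrm{coker}\big(B'^*\otimes\mathcal O\to A^*\otimes\mathcal O(1)\big)$$
of rank three, and a point of $Y'=Y(V^*;k-3,k)$. Modulo changes of the splitting of $B$, the transpose of $\psi$ is an arbitrary map $V\otimes\mathcal O\to S'$. Therefore
$$X_m\simeq\mathbb P\big(V^*\otimes H^0(S')\big),\tag{22}$$
where the bundle on $Y'$ has rank $6k+9$. For large $k$ the variety $Y'$ is free by (8).

On the other hand, Gaeta's resolution (see [12]) for $m+3=(k+1)(k+2)/2+2$ general points is
$$0\to\mathcal O(-k-3)^2\oplus\mathcal O(-k-2)^{k-3}\to\mathcal O(-k-1)^k\to I_Z\to0.$$
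It gives $X_{m+3}\simeq\mathrm{Gr}(2,H^0(S'(1)))$ over the same $Y'$. The bundle $H^0(S'(1))$ has rank $3k+9$ and maps onto $H^0(I_Z(k+3))$. By (21), condition (17) holds for it with $j=9$.

This bundle has the same weight as the one in (22). The index divides $3k$ and $3(k-3)$, so there is a bundle $U'$ of this weight and of rank nine. With $X'=\mathrm{Gr}(2,U')$, equation (18) for $m+3$ points reads
$$\Sigma\times X_{m-6}\simeq\Sigma\times X'\times\mathbb A^{6k-18}.$$

The index becomes one on $\mathbb P(U')$. It also becomes one on $X'$, where ranks two and nine both occur. The two projections of their fibre product over $Y'$ therefore give $\mathbb P(U')\times\mathbb A^{14}\simeq X'\times\mathbb A^8$. From (22), (4) and (5) we obtain
$$X_m\simeq\mathbb P(U')\times\mathbb A^{6k}\simeq X'\times\mathbb A^{6k-6}\simeq\Sigma\times X'\times\mathbb A^{6k-18}.$$
Again (19) holds.

## 7. The Case $\chi=0$

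In this case
$$X_m\simeq Y(W;a,b),\qquad br_2-ar_1=1,\qquad q=2m-1.$$
The fibres in (13) are points, so a different fibration is needed. For $r\le5$ we construct one from a canonical quotient of the Kronecker module. For $r\ge13$ we use the reducibility of $W$.

### 7.1 Ranks One, Two and Five

For these ranks there is an equivariant map $W\to\mathrm{Hom}(M_1,M_2)$, with $M_i$ irreducible of dimension $3r_i$:

| $r$ | $(r_1,r_2)$ | $W$ | $M_1\to M_2$ |
|---|---|---|---|
| $1$ | $(1,1)$ | $V^*$ | $V^*\to\Lambda^2V^*$, by exterior product |
| $2$ | $(1,1)$ | $S^2V^*$ | $V\to V^*$, by contraction |
| $5$ | $(1,2)$ | $H^0(T_{\mathbb P^2}(1))$ | $V^*\to S^2V^*$, by derivation |
| $5$ | $(2,1)$ | $H^0(T_{\mathbb P^2}(1))$ | the transpose of the preceding map |

Here $H^0(T_{\mathbb P^2}(1))$ is identified with the divergence-free quadratic vector fields on $V$. A Kronecker module $T$ induces a linear map
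$$T^\flat:A\otimes M_1\to B\otimes M_2.$$

We claim that $T^\flat$ is injective for general $T$, so that its cokernel has dimension three. In each case there is a small module $g$ with $g^\flat$ invertible:

- For $r=1$, take the $2\times2$ matrix $x\,1+yP_1+zP_2$ with $[P_1,P_2]$ invertible. As in Strassen [21], $\det g^\flat=\pm\det[P_1,P_2]$.
- For $r=2$, take the $1\times1$ matrix given by a nondegenerate conic.
- For $r=5$, take the row or column formed by the vector fields $(y^2,z^2,x^2)$ and $(yz,zx,xy)$.

A direct sum of copies of $g$ and one further block gives a module of dimension $v=(a,b)$ with $T^\flat$ injective. The further block has dimension $(0,1)$, with two exceptions. For $r=1$ and $a$ odd, it is the column $(x,y)$. For $(r_1,r_2)=(1,2)$, it is the first vector field above. This proves the claim. It also shows that $v=t\dim g+O(1)$, with $t$ of order $\sqrt m$.

Let $f'$ be the homogeneous Kronecker module given by the inclusion
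$$\ker(M_2^*\otimes W\to M_1^*)\subset M_2^*\otimes W.$$
The usual two-term complex computing $\mathrm{Ext}^\bullet(T,f')$ reduces to the transpose of $T^\flat$. Hence, for general $T$,
$$\dim\mathrm{Hom}(T,f')=3,\qquad\mathrm{Ext}^1(T,f')=0,\qquad\mathrm{Ext}^\bullet(g,f')=0.$$

Put $\theta=\langle\dim g,\cdot\,\rangle$. Then $\theta(f')=0$, and $\theta\le0$ on submodules of $f'$. So $f'$ is semistable in the sense of King [15]. Let $f$ be a stable quotient with $\theta(f)=0$. It is homogeneous, since $f'$ has finitely many stable factors and $\tilde G$ is connected and simply connected.

We have $\mathrm{Ext}^1(T,f)=0$, and $\dim f$ is proportional to $\dim f'$. Therefore $L=\mathrm{Hom}(T,f)^*$ has a dimension $s\in\{1,2,3\}$ which does not depend on $t$.

For large $m$ the canonical map $T\to f\otimes L$ is onto. Indeed, its image has one of finitely many dimension vectors $w$. The modules of dimension $v$ with a chosen quotient of dimension $w$ form a variety of dimension $\dim R+\langle v-w,w\rangle$. As $T$ is general,
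$$0\le\langle v-w,w\rangle=t\,\theta(w)+O(1).$$
This forces $\theta(w)=0$. By stability the image is $f\otimes L_0$ for some $L_0\subset L$, and the definition of $L$ gives $L_0=L$.

We thus have a canonical extension
$$0\to T'\to T\to f\otimes L\to0.\tag{23}$$
Since $T$ is indecomposable, its class embeds $L$ in $U=\mathrm{Ext}^1(f,T')$. Conversely, a general extension of this form has $\dim\mathrm{Hom}(T,f)=s$, by semicontinuity. So $X_m\simeq\mathrm{Gr}(s,U)$ over $Y(W;v-s\dim f)$. The value of $q$ for this base is $2m-O(\sqrt m)$, so the base is free for large $m$.

We now translate (23) into sheaves. Sending a Kronecker module to the complex $A\otimes E_1\to B\otimes E_2$ is fully faithful on derived categories, because $(E_1,E_2)$ is a strong exceptional pair. The cokernel of the complex of $f$ is homogeneous, hence locally free. It is also a quotient of $I_Z$, so it vanishes.

Let $F$ be the kernel of this complex. It is a homogeneous subbundle of a sum of copies of $E_1$. With $S=\mathrm{coker}\,T'$, the sequence (23) becomes
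$$0\to F\otimes L\to S\to I_Z\to0,\qquad U=\mathrm{Hom}(F,S).$$
This is the situation of Sec. 5, with $\epsilon=1$.

Up to a twist by $\mathcal O(-\lfloor\gamma\rfloor)$, the bundle $F$ belongs to a finite list. The higher groups $\mathrm{Ext}^i(F,S)=\mathrm{Ext}^{i+1}(f,T')$ vanish. Since $\chi(I_Z,F)=-s$, Riemann–Roch gives
$$u=\chi(F,S)=-3c_1(F)-s+s\,\chi(F,F)\longrightarrow\infty.$$
So (20) holds for large $m$.

It remains to verify (17) with $j=6$. For $r=2$ and $r=5$ the bundle $E_1^*\otimes E_2(-2)$ is globally generated. Hence so is $F^*\otimes E_2(-2)$, and (14) holds.

For $r=1$ we have $m=k(k+1)/2$ and $E_1=\mathcal O(-k-1)$. The image of $U$ in $\mathrm{Hom}(F,I_Z)$ has codimension at most the constant $c=s\dim\mathrm{Ext}^1(F,F)$. Choose $c+1$ disjoint sets of six points in $Z$. By (21) with $d=k+1$, and restriction to $F$, the space $\mathrm{Hom}(F,I_Z)$ maps onto the sum of the $\mathrm{Hom}(F_p,Q_p)$ over all these points.

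A subspace of codimension at most $c$ in a direct sum of $c+1$ spaces projects onto at least one of them. So (17) holds for one of the chosen sets. The variety of ordered configurations is irreducible, so by permutation (17) holds for any six points of a general $Z$. This proves (19) for large $m$ with $\chi=0$ and $r\le5$.

### 7.2 Larger Ranks

For $r\ge13$ and large $m$ we show directly that $X_m$ is standard.

Put $\ell=\ell(W)$. We have $(\ell+2)^3/8<3r$. For $\ell\le4$ this follows from $27<39$, and for $\ell\ge5$ it follows from (16). So $W$ is reducible.

Write $W=W'\oplus W''$, with $N''=\dim W''$ as large as possible subject to $N''\le N/2$. Then $N''\ge3$. By (16), $N''\to\infty$ as $N\to\infty$.

After transposing if necessary, we may assume $a\le b$. The numbers $a$ and $b$ are coprime, and $b/a\le r/2+1$ because $r_1,r_2\le r/2$. The value of $q$ for $Y'=Y(W';a,b)$ is therefore at least
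$$ab\Big(\frac{3r}2-\frac r2-2\Big)=ab(r-2)\ge\frac{11}{39}(2m-1).$$
So $Y'$ is free for large $m$. The no-name lemma, applied to $\mathrm{Hom}(A,B\otimes W'')$, gives
$$X_m\simeq Y'\times\mathbb A^{N''ab}.\tag{24}$$

Since $\gcd(a,b)=1$, some product of powers of $\det A$ and $\det B$ has the same weight as $A^*$ on $\mathbb G_m$. The remaining discrepancy is a character of $\mu_3$. We can thus choose a sum $M$ of copies of $\mathbb C$, $V$ or $V^*$, with $a\le\dim M\le a+2$, such that $\mathrm{Hom}(A,M)$ has index one. Then
$$D:=\mathbb P(\mathrm{Hom}(A,M))\times\mathbb M\simeq Y'\times\mathbb A^{a\dim M+17}.$$

A general point of $\mathbb P(\mathrm{Hom}(A,M))$ is the same as a subspace $A\subset M$ of dimension $a$, together with a quotient of $A\otimes W'^*$ of dimension $b$. So $D$ is a tower of two Grassmann bundles over $\mathbb M$, with weights that are characters of $\mu_3$. There are two possibilities.

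If $V$ has index one on $D$, then $D\times\mathbb A^2\simeq D\times\mathbb P^2$. Every weight has index one on $\mathbb M\times\mathbb P^2$, so $D\times\mathbb P^2\simeq\mathbb M\times\mathbb P^2\times\mathbb A^n$.

Otherwise every bundle of nontrivial weight on $D$ has rank divisible by three. The ranks and weights of the two tautological bundles then occur already on $\mathbb M$, so $D\simeq\mathbb M\times\mathbb A^n$.

In either case $D\times\mathbb A^8$ is standard, by (6). In view of (24), it suffices to have
$$N''ab\ge a(a+2)+25.$$
Now $N''ab-a(a+2)\ge(N''-3)ab+2a(b-1)$. This tends to infinity with $m$, because $2m-1\le Nb^2$ forces $N$ or $b$ to be large. So $X_m$ is standard.

## 8. Rationality

By Secs. 6 and 7 there is an $m_1\ge12$ such that, for every $m\ge m_1$, either $X_m$ is standard or (19) holds. Since $X_{m-6}$ is free, (19) can be written
$$X_m\simeq X_{m-6}\times\mathbb A^{12}.\tag{25}$$

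Start from a large $m$ and apply (25) repeatedly. If we meet a standard variety, then $X_m$ is standard. Otherwise we reach
$$X_m\simeq X_{m'}\times\mathbb A^{2(m-m')},\qquad m_1-6\le m'<m_1.$$
Only six values of $m'$ can occur, so (7) shows that $X_m$ is standard once $m$ is large enough. Hence $X_m/G$ is rational for all sufficiently large $m$.

It remains to identify the type of the action. The form of $\mathbb P^2$ over $\mathbb C(X_m/G)$ carries a zero-cycle of degree $m$. If $3\nmid m$, this form is split. So $X_m\simeq G\times(X_m/G)$, which gives the first line of (1).

If $3\mid m$, then $X_m$ is dominated equivariantly by $\mathbb M\times X_3^{m/3}\simeq\mathbb M\times\mathbb A^{2m}$. This variety has no equivariant rational map to $G$, because the generic division algebra of degree three is not split. The standard variety $X_m$ must therefore be $\mathbb M\times\mathbb A^{2m-18}$. This completes the proof of (1).

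When $3\nmid m$, a single step (25) is enough for rationality. Indeed, $X_{m-6}\simeq G\times(X_{m-6}/G)$, so $X_m/G$ is birational to $X_{m-6}\times\mathbb A^4$, which is rational by [19].

This gives explicit values. Write $m=k(k+1)/2+s$ with $1\le s\le k/2$. Gaeta's resolution has the form (10), with line bundles and
$$a=k-2s,\qquad b=k-s+1,\qquad u=3k+6.$$
If $3ab-a^2-b^2\ge24$, then $Y$ is free by (8). Also $b\ge5$, which implies (20). So $X_m/G$ is rational for every such $m$ prime to three. The first values obtained in this way are $m=29,37,46,47$.
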